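\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{re}[thm]{Remark}

\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Kos}{\operatorname{Kos}}
\newcommand{\Wedge}{{\textstyle\bigwedge}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}

\begin{document}

\title[Identities of nilpotent-by-nilpotent Lie algebras]{Finite bases of identities for nilpotent-by-(class three) Lie algebras}
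\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Specht problem for Lie algebras asks whether, in characteristic zero, the identities of every Lie algebra follow from finitely many of them. We prove that they do whenever the fourth term of the lower central series is nilpotent. This extends theorems of Krasil'nikov, where the second term is nilpotent, and of Volichenko, where the third term is Abelian. Our proof turns systems of identities into equivariant modules on an infinite-dimensional space of tensors of order at most three, and bounds the syzygies of those modules.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An {\em identity} of a Lie algebra is a Lie polynomial that vanishes under all substitutions of elements of the algebra. A class of Lie algebras defined by identities is a {\em variety}. It is {\em finitely based} if finitely many identities define it, and it has the {\em Specht property} if it and all its subvarieties are finitely based. Throughout, the ground field $K$ has characteristic zero. Kemer proved that all varieties of associative $K$-algebras are finitely based \cite{Kemer}. The same question for Lie algebras is open \cite[Problem 8.9]{Drensky}, even for solvable ones.

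To describe the varieties that we treat, write $\gamma_1L=L$ and $\gamma_{i+1}L=[L,\gamma_iL]$. The variety $\fN_c\fN_d$ consists of the Lie algebras with
\[ \gamma_{c+1}(\gamma_{d+1}L)=0, \]
that is, those having an ideal of nilpotency class at most $c$ with quotient of class at most $d$. It is defined by a single identity.

\begin{thm}[Main Theorem I]
For every $c$, the variety $\fN_c\fN_3$ has the Specht property. Equivalently, every Lie algebra $L$ over $K$ with $\gamma_4L$ nilpotent has a finite basis of identities.
\end{thm}

No bound is imposed on the number of variables in the identities, and this is where the difficulty lies: for identities in a fixed finite number of variables, Stovba proved the corresponding statement for all $\fN_c\fN_d$ \cite{Stovba}. The hypothesis on $K$ cannot simply be dropped, since in characteristic two already $\fN_1\fN_2$ has subvarieties that are not finitely based \cite{VaughanLee}.

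Our second theorem holds for all $d$ and connects the problem with equivariant commutative algebra. Call a polynomial representation of $\GL=\bigcup_n\GL_n(K)$ {\em finite} if it has finite length.

\begin{thm}[Main Theorem II]
Fix $d$. Suppose that for all finite polynomial representations $P,W$, with $P$ concentrated in degrees $1,\ldots,d$, the $\GL$-stable $\Sym(P)$-submodules of $\Sym(P)\otimes W$ satisfy the ascending chain condition over the algebraic closure of $K$. Then $\fN_c\fN_d$ has the Specht property for all $c$.
\end{thm}

Whether this hypothesis always holds is a central question on $\GL$-algebras; see \cite{CDS}. Draisma proved its set-theoretic version \cite{Draisma}. The module-theoretic version is known for $P$ of degree one \cite{SS19}, for a single symmetric or exterior square \cite{NSS}, and for such a square plus one copy of the standard representation \cite{SS22}. For Main Theorem I we need arbitrarily many summands of degrees two and three, and most of the paper is spent on these.

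The guiding observation is that a cubic tensor satisfying a non-trivial equation vanishes on a subspace of finite codimension, and that this subspace can be chosen to depend equivariantly on the tensor. Once the subspace is fixed, what remains of the tensor has order at most two. To return from a fixed subspace to a varying one, we use an explicit complex that plays the role of the cohomology of a super Grassmannian. In degree $n$ its cohomological amplitude is $O(\sqrt n)$. This is too small to destroy a {\em linear} bound on the degrees of syzygies, and so it is such a bound that we carry through the induction.

The paper is arranged as follows. Section~\ref{sec:form} formulates the syzygy bound and states the results that we quote. Section~\ref{sec:generic} studies generic points and constructs the subspace just mentioned. Sections~\ref{sec:descent} and~\ref{sec:free} contain the two induction steps, for tensors that do and do not satisfy an equation. Section~\ref{sec:proofs} proves the main theorems, and Lie algebras reappear only there.

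For comparison, we list the closest earlier results on identities that we know of.
\begin{description}
\item[Nilpotent-by-Abelian algebras] The Specht property of $\fN_2\fN_1$ is due to Bryant and Vaughan-Lee \cite{BVL}, and that of $\fN_c\fN_1$ to Krasil'nikov \cite{Krasilnikov}. The strategy of making layers of identities into modules over commutative rings comes from this line of work.
\item[Abelian-by-(class two) algebras] The Specht property of $\fN_1\fN_2$ is due to Volichenko \cite{Volichenko}.
\item[Finite-dimensional algebras] These are finitely based by Iltyakov's theorem \cite{Iltyakov}, which neither implies nor follows from ours.
\end{description}

We should be clear about what is not achieved. We do not solve the general Specht problem, nor the case $d\geq4$; Remark~\ref{re:four} shows where the argument stops. Moreover, the proof gives no bound on the degrees of the identities in a basis.

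\section{Functorial formulation of the main results}\label{sec:form}

Strict inclusions are preserved under field extension, so from now on $K$ is algebraically closed. Even for statements about ordinary vector spaces we will need superspaces. The sign rule is in force, subspaces and chosen elements are homogeneous for the parity, and $\Pi$ denotes parity change.

A {\em polynomial functor} is a functor $V\mapsto\bigoplus_\lambda F_\lambda\otimes S_\lambda(V)$, where the $S_\lambda$ are the Schur functors and the $F_\lambda$ are superspaces. The summand labelled $\lambda$ has {\em degree} $|\lambda|$. Algebras, ideals and modules are taken in this category, and algebras are supercommutative. {\em Finitely generated} means generated by a subfunctor of finite length. A non-zero algebra is a {\em domain} if products of non-zero ideals are non-zero, and an ideal is {\em prime} if the quotient is a domain.

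Set $V_n=K^{1|1}\otimes K^n$ and $\bV=\bigcup_nV_n$. On $\bV$ act the group $\GL$, through the second factor, and the Lie superalgebra $\fg=\bigcup_n\mathfrak{gl}(V_n)$. By super Schur--Weyl duality \cite{BR,Sergeev}, the $\fg$-stable subspaces of $F(\bV)$ correspond to the subfunctors of $F$, and $S_\lambda(K^{r|s})\neq0$ if and only if $\lambda_{r+1}\leq s$. In that case we say that $\lambda$ lies in the {\em $(r|s)$-hook}.

Consider an algebra
\[ A=R\otimes\Sym(P), \]
where $R$ is an ordinary finitely generated commutative $K$-algebra and $P$ is a finite direct sum of irreducible functors. Give $R$ {\em weight} zero and each summand of $P$ a positive integer weight. All $A$-modules are graded by weight. For a module, or a complex of modules, $M$, let $\Kos(M)=\Wedge^\bullet(P)\otimes M$ be the Koszul complex and $H_l(M)$ its homology. For a module, $H_l(M)=\Tor_l^{\Sym(P)}(M,K)$.

\begin{de}
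A finitely generated $A$-module $M$ is {\em good} if there is a constant $C$ such that, for all $l$, $H_l(M)$ is concentrated in weights at most $C(l+1)$.
\end{de}

\begin{thm}[Main Theorem III]
If all summands of $P$ have degree at most three, then every finitely generated $A$-module is good.
\end{thm}

\begin{re}\label{re:basic}
\begin{enumerate}
\item If $M$ is finitely generated and $M/N$ is good, then $N$ is finitely generated. Indeed, $H_0(N)$ has bounded weights, and each weight component of $M$ is Noetherian over $R$. If two terms in a short exact sequence of finitely generated modules are good, then so is the third.
\item Write $M=(A\otimes W)/N$, and replace $N$ by its initial submodule for the degree in one summand of $P$. The Koszul homology of $M$ has a filtration whose associated graded is a subquotient of the Koszul homology of the new module. So it suffices to treat modules graded by the degree in each summand separately, and for these, goodness does not depend on the weights. Therefore, in proving the theorem for a given $P$, we may and will give a summand of degree $j$ the weight $\max(j,1)$.
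\end{enumerate}
\end{re}

We quote three results. In the first two, $B$ is an ordinary commutative algebra with a polynomial $\GL$-action, generated by finitely many orbits.

\begin{thm}[\cite{Draisma}; see also \cite{BDES}]\label{thm:Dr}
The $\GL$-stable radical ideals of $B$ satisfy the ascending chain condition.
\end{thm}

\begin{thm}[Generic freeness \cite{Snowden21}; as stated in {\cite[\S2]{CDS}}]\label{thm:gf}
Suppose that $B$ is an integral domain, and let $N$ be a polynomial $\GL$-equivariant $B$-module generated by finitely many orbits. Let $G(n)\subseteq\GL$ be the block subgroup acting on the coordinates after the first $n$. Then there are $n$, a non-zero $G(n)$-invariant $h\in B$, and a finite polynomial $G(n)$-representation $W$ such that $N[1/h]\cong B[1/h]\otimes W$ equivariantly.
\end{thm}

The third is read off from the Betti numbers computed by Raicu and Weyman.

\begin{thm}[\cite{RW}]\label{thm:RW}
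Let $V,U$ be finite-dimensional even spaces, and let $I_{a\times b}\subseteq\Sym(V\otimes U)$ be the ideal $\bigoplus_{\lambda_a\geq b}S_\lambda V\otimes S_\lambda U$. Then $\Tor_l(\Sym(V\otimes U)/I_{a\times b},K)$ is concentrated in degrees at most $l+ab+(a+b)\sqrt l$.
\end{thm}

\section{Generic points and tensors of low order}\label{sec:generic}

In this section $\cO$ is a finitely generated algebra. The first two lemmas are essentially due to Snowden \cite{Snowden24}. We prove them because our algebras may have odd generators.

\begin{lem}\label{lem:null}
A finitely generated ideal $J\subseteq\cO$ is nilpotent if all elements of $J(\bV)$ are nilpotent.
\end{lem}

\begin{proof}
We may assume that $J$ is generated by one multilinear element $f(v_1,\ldots,v_n)$. We show by induction on $i$ that there is a $k$ with the following property: a product of $k$ values of $f$ vanishes whenever the first $n-i$ arguments are the same homogeneous vectors in all factors. For $i=0$ this is the hypothesis, as there are finitely many parity patterns.

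Assume it for $i$. Taking the common $(n-i)$-th argument even, respectively odd, and polarising, we find that the product vanishes when these $k$ arguments are symmetrised, respectively antisymmetrised. Every partition of $k^2$ has a row or a column of length at least $k$. Hence $V^{\otimes k^2}$ is spanned by tensors that are symmetric or antisymmetric in some $k$ positions, and $k^2$ works for $i+1$. The case $i=n$ is the lemma.
\end{proof}

\begin{lem}\label{lem:simple}
Let $\cO$ be a domain. Then the nilradical $\fn$ of $\cO(\bV)$ is prime, $\cO(\bV)$ embeds in the local ring $\Lambda=\cO(\bV)_\fn$, and the only $\fg$-stable ideals of $\Lambda$ are $0$ and $\Lambda$.
\end{lem}

\begin{proof}
Call an ideal of $\cO(\bV)$ {\em thin} if it contains no non-zero $\fg$-stable ideal. By Lemma~\ref{lem:null}, $\fn$ is thin. By Theorem~\ref{thm:Dr} there is an ideal $\fq$ that is maximal among the thin, radical, $\GL$-stable ideals. Suppose that $ab\in\fq$ with $a,b\notin\fq$. Annihilators in a reduced ring are stable under derivations, so $\fa=(\fq:b)$ and $\fa'=(\fq:\fa)$ are radical, $\GL$-stable, and larger than $\fq$. Each then contains a non-zero $\fg$-stable ideal, and the product of these lies in $\fq$, a contradiction. So $\fq$ is prime.

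Localise at a minimal prime $\fq_0\subseteq\fq$. A proper $\fg$-stable ideal of the localisation contracts to a $\fg$-stable ideal inside $\fq_0$, hence to zero. In particular, the localisation map is injective. Elements of $\fq_0$ become nilpotent under it, so $\fq_0=\fn$.
\end{proof}

For a domain $\cO$, let $\Omega$ be the residue field of $\Lambda$. For an $\cO$-module $M$, write $M_\Lambda$ and $M_\Omega$ for the base changes of $M(\bV)$. We call $M_\Omega$ the {\em fibre} of $M$, and say that $M$ is {\em torsion} if $M_\Lambda=0$.

\begin{lem}\label{lem:free}
Let $M$ be a finitely generated module over a domain $\cO$. Then $M(\bV)[1/h]$ is free over $\cO(\bV)[1/h]$ for some even $h\notin\fn$. If $M$ is torsion, then it is killed by a non-zero ideal. On the category of all $\cO$-modules, the fibre is an exact functor that vanishes precisely on the torsion modules.
\end{lem}

\begin{proof}
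Apply Theorem~\ref{thm:gf} to $\cO(\bV)/\fn$ and to the even and odd parts of $M(\bV)/\fn M(\bV)$. By semisimplicity we can lift $h$ and $W$ equivariantly, obtaining a map
\[ \cO(\bV)[1/h]\otimes W\to M(\bV)[1/h] \]
that is an isomorphism modulo $\fn$. It is surjective: take $G(m)$-invariants for $m\geq n$, and use that the nilradical of $\cO(V_m)$ is nilpotent. Each $\xi\in\fg$ lifts to an operator on the free module that satisfies the Leibniz rule and preserves the kernel. Hence the coefficients of the elements of the kernel generate a $\fg$-stable ideal. It lies in $\fn[1/h]$, so it is zero.

Suppose that $M$ is torsion and generated by a finite subfunctor $W'$ of degree at most $g$. Some even $h\notin\fn$ kills $W'(V_g)$. The space $W'(\bV)$ is spanned by the results of applying at most $g$ elements of $\fg$ to $W'(V_g)$, so $h^{g+1}$ kills it. Thus the annihilator of $M$ is non-zero. The last statement follows by writing a module as the union of its finitely generated submodules.
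\end{proof}

Let $\partial^j\cO(V)$ be the part of $\cO(V\oplus K^j)$ that is multilinear in the $j$ new basis vectors. Thus $\partial^j\cO$ is an $\cO$-module. Substituting vectors for the new basis vectors turns its elements into $j$-linear forms with values in $\cO$. Let $D^j\subseteq\partial^j\cO$ be the submodule spanned by the products of two elements that involve complementary non-empty sets of new basis vectors; in particular $D^1=0$. Elements of $D^j_\Lambda$ are called {\em decomposable}.

The next lemma is a form of the derivative argument of \cite{Draisma}. Write $A=B\otimes\Sym(P_e)$, where $P_e=Q_1\oplus\cdots\oplus Q_k$ consists of the summands of $P$ of the highest degree $e\geq1$.

\begin{lem}\label{lem:relation}
Let $\cO=A/\fp$ be a domain with $\fp\neq(\fp\cap B)A$. After renumbering, there are isomorphic summands $Q_1,\ldots,Q_t$, corresponding non-zero multilinear elements $x_i\in Q_i(K^e)$, and even $\fg$-invariants $a_1=1,a_2,\ldots,a_t\in\Lambda$ such that $y=\sum_ia_ix_i$ is decomposable.
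\end{lem}

\begin{proof}
Let $U$ be the multilinear part of $P_e(K^e)$, and let $U_0$ be the kernel of $\Lambda\otimes U\to(\partial^e\cO/D^e)_\Lambda$. Take a multilinear $f\in\fp\setminus(\fp\cap B)A$ of least degree. Some partial derivative of $f$ with respect to a coordinate from $P_e$ lies outside $(\fp\cap B)A$, and by minimality it lies outside $\fp$. Regard the $e$ arguments of that coordinate as the new basis vectors. As $B$ is generated in degrees below $e$, the relation $f=0$ becomes a non-zero element of $U_0$.

The module $U_0$ is stable under $\fg$ and under the symmetric group $S_e$. Applying a suitable Young symmetriser gives a non-zero element $\sum_ia_ix_i$ of $U_0$, where the $x_i$ are corresponding elements of summands that are isomorphic up to parity. Choose one with minimal support. The first coefficients of the elements of $U_0$ supported there form a non-zero $\fg$-stable ideal, so we may take $a_1=1$. Applying $\xi\in\fg$ now shrinks the support, so $\xi a_i=0$ for all $i$. Odd invariants vanish by Lemma~\ref{lem:simple}.
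\end{proof}

The following proposition is the only place where we use that $e\leq3$.

\begin{prop}\label{prop:forms}
Let $\cO$ be a domain, let $1\leq e\leq3$, and let $y\in\cO(K^e)$ be multilinear and decomposable. Then there is a finite subfunctor $Z\subseteq\partial^1\cO$ with the following property. The linear forms $\bV_\Omega\to\Omega$ given by the elements of $Z(\bV)$ span a finite-dimensional space, and the $\Omega$-valued form given by $y$ vanishes on their common kernel.
\end{prop}

Here $\bV_\Omega=\Omega\otimes\bV$, and similarly $\bV_\Lambda=\Lambda\otimes\bV$. The proposition will follow from a lemma on submodules of the latter.

\begin{lem}\label{lem:corank}
Let $N\subseteq\bV_\Lambda$ be a non-zero $\fg$-stable submodule. Then $\bV_\Lambda/N$ is free of finite rank, and every $\Lambda$-linear form on it is, up to a unit, given by an element of $\partial^1\cO(\bV)$.
\end{lem}

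\begin{proof}
We have $N=N^\circ_\Lambda$ for a submodule $N^\circ$ of $V\mapsto\cO(V)\otimes V$. By Lemma~\ref{lem:free} the quotient is free, and some $t=\sum_ic_iv_i\in N^\circ(V_m)$, with the $v_i$ basis vectors, has $c_1\notin\fn$. For a basis vector $v$ outside $V_m$, let $\xi_v\in\fg$ send $v_1$ to $v$ and kill the other basis vectors. Then
\begin{equation}\label{eq:xi}
c_1v+\sum_i(\xi_vc_i)v_i\in N,
\end{equation}
so the rank is finite.

Let $\ell$ be a linear form that kills $N$. The maps $v\mapsto\xi_vc_i$ are given by elements of $\partial^1\cO(V_m)$. Applying $\ell$ to \eqref{eq:xi} and clearing denominators, we find $n\geq m$, a unit $s$ and $\phi\in\partial^1\cO(V_n)$ such that $\phi=s\ell$ on the span $V'$ of the basis vectors outside $V_n$. So $\phi$ kills $N^\circ(V')$. An endomorphism of $\bV$ that fixes $V_n$ and maps $V'$ onto $\bV$ shows that $\phi$ kills $N^\circ(\bV)$. Finally, \eqref{eq:xi} for a copy of $t$ in $N^\circ(V')$ shows that $V'$ generates $\bV_\Lambda/N$. Hence $\phi=s\ell$.
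\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:forms}]
It suffices to find a non-zero $\fg$-stable $N\subseteq\bV_\Lambda$ on which $y$ vanishes. Indeed, the elements of $\partial^1\cO$ that kill $N$ form a subfunctor, and by Lemma~\ref{lem:corank} a finite subfunctor $Z$ of it cuts out the fibre of $N$. For $e=1$ we have $y=0$, so assume $e\geq2$.

First we find a non-zero $\fg$-stable $N_1$ such that the pairing
\[ y:N_1\times N_1^{\otimes(e-1)}\to\Lambda \]
has finite rank over $\Omega$. For $e=2$, take $N_1=\bV_\Lambda$. For $e=3$, substituting a vector in each of the three arguments of $y$ gives a map $\bV_\Lambda\to(\partial^2\cO/D^2)_\Lambda^{\oplus3}$. Since $y$ is decomposable, its image lies in a finitely generated $\Lambda$-module. So its kernel $N_1$ is non-zero, by exactness of the fibre. For $u$ in the fibre of $N_1$, the three bilinear forms obtained by substituting $u$ have finite rank over $\Omega$.

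Over $\Omega$, write $y$ as a finite sum of products $\ell\cdot q$ of a linear and a bilinear form. For each of the three positions of $\ell$, arrange that some of the $q$ have finite rank and that the others are linearly independent modulo forms of finite rank. The forms $\ell$ that accompany the latter vanish on the fibre of $N_1$. On that fibre $y$ is therefore a finite sum of products of three linear forms, as required.

Now choose free submodules $N'\subseteq N_1$ and $T'\subseteq N_1^{\otimes(e-1)}$ of finite rank that are perfectly paired and account for the full rank over $\Omega$. Let $N\subseteq N_1$ be the orthogonal of $T'$, and let $T\subseteq N_1^{\otimes(e-1)}$ be that of $N'$. These are complements to $N'$ and $T'$. The values $y(N,T)$ lie in the maximal ideal, and by the Leibniz rule they generate a $\fg$-stable ideal. So they vanish, and $N$ is the left kernel of the pairing. It is $\fg$-stable, and it is non-zero because $N_1$ has infinite rank.
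\end{proof}

\section{Descent from a subspace of finite codimension}\label{sec:descent}

The complex constructed in this section is modelled on the Kempf--Lascoux--Weyman method of pushing forward from a Grassmannian \cite{Weyman}, which was applied to algebras generated in degree one in \cite{SS19}. Fix $r,s\geq0$ and set $a=r+1$, $b=s+1$.

Let $F(X,E)$ be a polynomial functor of two variables, with a natural action of the Lie superalgebra of those endomorphisms of $X\oplus E$ that preserve $X$. Given $V$, let $E$ be a second copy of $V$, with identification $\pi:V\to E$, and set
\[ X=V\oplus\Pi E,\qquad G=F(X,E). \]
Define an odd endomorphism $\delta$ of $X\oplus E$ by $v\mapsto\Pi\pi v$ on $V$, by $z\mapsto-\Pi z$ on $E$, and by zero on $\Pi E$. It preserves $X$, has square zero, and kills the image of
\[ \iota:V\to X\oplus E,\qquad v\mapsto v+\pi v. \]
So $G$ is a cochain complex, graded by the degree in $\Pi E$.

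Forgetting $\pi$, view $G$ as a functor of $E$, through both $\Pi E$ and $E$. Let $G'$ be the sum of its isotypic components outside the $(r|s)$-hook. The class of such components is closed under tensoring with polynomial functors of $E$. Hence $G'$ is stable under $\Hom(V,\Pi E)$, and therefore under $\delta$. Define
\[ \Gamma F=G/G'. \]
This is a complex of polynomial functors of $V$, and $\Gamma$ is exact in $F$.

\begin{lem}\label{lem:amp}
Let $F=S_\mu(X)\otimes S_\lambda(E)$, with $\Hom(E,X)$ acting as zero. If $\lambda$ lies outside the hook, then $\Gamma F=0$. In all cases, $H^j(\Gamma F)=0$ for $j>ab+(a+b)\sqrt{|\mu|}$.
\end{lem}

\begin{proof}
The first statement is clear. For the second we may take $V$ even. The functor $F$ is a summand of $\Wedge(X\otimes U')\otimes\Sym(E\otimes U'')$, in $U'$-degree $|\mu|$, for suitable even spaces $U',U''$. Applying $\Gamma$ to this functor gives the Koszul complex of
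\[ \Sym(V\otimes(U'\oplus U''))/I_{a\times b} \]
with respect to the variables $V\otimes U'$. Cohomological degree $j$ corresponds to Koszul degree $l=|\mu|-j$. The homology can be computed from the minimal free resolution over the whole polynomial ring, by setting the variables $V\otimes U'$ to zero. The remaining variables have $U'$-degree zero, so Theorem~\ref{thm:RW} gives $l+j\leq l+ab+(a+b)\sqrt l$.
\end{proof}

Now let $\cO$ be a domain that is a quotient of $R_0\otimes\Sym(P_e)$, where $R_0\to R$ is a homomorphism of finitely generated algebras. Let $y\in Q_1(K^e)$ be a non-zero multilinear element that is decomposable in $\cO$, where $e\leq3$. Take $Z$ from Proposition~\ref{prop:forms}. Let $X_0\subseteq\bV_\Omega$ be the common kernel, and let $r|s$ be the dimension of $E_0=\bV_\Omega/X_0$. Let $M$ be a finitely generated $A$-module on which $R_0\otimes\Sym(P_e)$ acts through $\cO$, and set
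\begin{equation}\label{eq:F}
F(X,E)=M(X\oplus E)\big/\big(Q_1(X),\ \phi(x):x\in X,\ \phi\in Z(X\oplus E)\big)M(X\oplus E).
\end{equation}
Through $\iota$, the complex $\Gamma F$ is a complex of $A$-modules, and it receives a map from $M$.

\begin{lem}\label{lem:generic}
The map $M\to\Gamma F$ is a quasi-isomorphism on fibres over $\cO$.
\end{lem}

\begin{proof}
Extend scalars to $\Omega$ and take $V=\bV_\Omega$. Choose a complement $E_1$ to $X_0$ in $V$. The projection $E\to E_0$ gives a surjection of complexes of $\cO(V)$-modules
\[ \Gamma F\to G_0=F(V\oplus\Pi E_0,E_0), \]
where on the right $\pi$ is the projection $V\to E_0$. We claim that it is an isomorphism on fibres. Its kernel is spanned by elements $g(v,z_2,\ldots,z_k)$, where $v\in X_0$ and $g:E^{\otimes k}\to G$ is natural in $E$.

The $a\times b$ rectangle lies outside the hook, but lies inside it once its corner is removed. So the rectangular isotypic component of $(E_1\oplus\Omega v)^{\otimes ab}$ contains a tensor $t$ that is linear in $v$ and has a non-zero component in $E_1^{\otimes(ab-1)}\otimes v$. The forms given by $Z(V)$ kill $v$ and span $E_1^*$. Choose $\phi_1,\ldots,\phi_{ab-1}\in Z(V)$ whose forms contract $t$ to a non-zero multiple of $v$. The image of $t$ under
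\[ u_1\otimes\cdots\otimes u_{ab}\mapsto(\iota\phi_1)(u_1)\cdots(\iota\phi_{ab-1})(u_{ab-1})\,g(u_{ab},z_2,\ldots,z_k) \]
lies in $G'$, because it comes from the rectangular component tensored with a polynomial functor of $E$. For $u\in V\subseteq X$, the relations in \eqref{eq:F} show that $(\iota\phi)(\pi u)$ acts on $G$ as $(\iota\phi)(\iota u)$, that is, as $\phi(u)\in\cO(V)$. So in the fibre this image is a non-zero multiple of $g(v,z_2,\ldots,z_k)$. This proves the claim.

Next, set $Y=E_1\oplus\Pi E_0$. Then
\[ V\oplus\Pi E_0\oplus E_0=\iota V\oplus Y,\qquad V\oplus\Pi E_0=\iota X_0\oplus Y. \]
Let $\delta'$ be the inverse of $\delta:E_1\to\Pi E_0$, extended by zero on $\iota V\oplus E_1$. It acts $\cO(V)$-linearly on $G_0$, and $\delta\delta'+\delta'\delta$ acts as the degree in $Y$. So $G_0$ is homotopy equivalent to its part of degree zero in $Y$. This part is $M(V)$ modulo $Q_1(X_0)$ and the $\phi(x)$ with $x\in X_0$. These elements of $\cO(V)$ vanish in $\Omega$, so its fibre is that of $M$.
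\end{proof}

\begin{prop}\label{prop:descent}
Assume Main Theorem III for algebras with fewer summands of degree $e$ and none of higher degree. Assume also that all finitely generated $A$-modules that are torsion $\cO$-modules are good. Then $M$ is good.
\end{prop}

\begin{proof}
Let $T_l(X,E)$ be the homology of the Koszul complex $\Wedge^\bullet(P(X\oplus E))\otimes F(X,E)$. The functor $X\mapsto P(X\oplus K^{r|s})$ has the same summands of degree $e$ as $P$, and $Q_1(X)$ kills $F(X,K^{r|s})$. By assumption, this module is good over the algebra generated by the other summands. Including $Q_1$ merely tensors its Koszul homology with $\Wedge^\bullet(Q_1)$. Hence every constituent $S_\mu(X)\otimes S_\lambda(E)$ of $T_l$ with $\lambda$ in the hook has weight $O(l+1)$, and so $|\mu|=O(l+1)$. Filter $T_l$ by the degree in $E$ and apply Lemma~\ref{lem:amp}. We find a constant $C$ such that
\begin{equation}\label{eq:bound}
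H^j(\Gamma T_l)\text{ has weights at most }C(l+1),\text{ and is zero for }j>C\sqrt{l+1}.
\end{equation}

The map $\iota$ induces a map of total complexes
\[ \Kos(\Gamma F)\to\Gamma\big(\Wedge^\bullet(P(X\oplus E))\otimes F\big). \]
This is a quasi-isomorphism. To see this, filter by the total degree in $\Pi E\oplus E$; the filtration is finite in each weight. On the associated graded, $\pi$ is replaced by zero. All maps then commute with $\GL(E)$, so passing to the hook components is exact. Moreover, for the remaining differential $E\to\Pi E$, the inclusion $\Wedge^lP(V)\to\Wedge^lP(V\oplus\Pi E\oplus E)$ is a homotopy equivalence, and it remains one after tensoring with $G$.

Consequently $H_i(\Gamma F)$ is built from subquotients of the $H^j(\Gamma T_l)$ with $l-j=i$. By \eqref{eq:bound}, only $l\leq2|i|+O(1)$ contribute. So $H_i(\Gamma F)$ has weights $O(|i|+1)$, and there is an $n\geq0$ such that it vanishes for $i<-n$.

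It follows that $H^j(\Gamma F)=0$ for $j>n$. Otherwise, a non-zero class of least weight among these cohomology modules would survive in the spectral sequence $H_l(H^j(\Gamma F))\Rightarrow H_{l-j}(\Gamma F)$. Then $H_0(H^n(\Gamma F))=H_{-n}(\Gamma F)$ has bounded weights, so $H^n(\Gamma F)$ is finitely generated. If $n>0$, it is torsion by Lemmas~\ref{lem:generic} and~\ref{lem:free}, hence good. Truncating it away leaves a complex whose Koszul homology is again linearly bounded. Repeating this, we find that $H^0(\Gamma F)$ is finitely generated and good.

Finally, $M\to H^0(\Gamma F)$ has torsion kernel and cokernel. The cokernel is good, hence so is the image. By Remark~\ref{re:basic} the kernel is then finitely generated, hence good, and so $M$ is good.
\end{proof}

\section{Tensors that satisfy no equation}\label{sec:free}

We keep the notation $A=B\otimes\Sym(P_e)$. The argument in this section follows the pattern of Nagpal's shift theorem \cite{Nagpal} and of \cite{NSS}: we map a module to one that is built from induced modules, with a cokernel generated in lower degree.

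\begin{prop}\label{prop:free}
Let $\cO=\bar B\otimes\Sym(P_e)$ be a domain, where $\bar B$ is a graded quotient of $B$. Assume that all finitely generated $B$-modules and all finitely generated torsion $\cO$-modules are good. Then all finitely generated $\cO$-modules are good.
\end{prop}

Note that $\bar B$ is a domain as well. Under the same assumptions, we first prove a lemma.

\begin{lem}\label{lem:semi}
Let $N$ be a finitely generated $\cO$-module with an additional grading, in which $\bar B$ has degree $0$ and $P_e$ has degree $e$. If $\Tor_1^{\Sym(P_e)}(N,K)$ is a torsion $\bar B$-module, then $N$ is good.
\end{lem}

\begin{proof}
We use induction on the number of degrees, in the additional grading, in which $N$ has generators. The lowest component $N_0$ is a finitely generated $\bar B$-module. After localising at the nilradical of $\bar B(\bV)$, the graded module $N(\bV)$ is free over $\Sym(P_e(\bV))$. So after this localisation the map $N_0\otimes\Sym(P_e)\to N$ is injective with free cokernel. By induction its cokernel is good.

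Its image $N'$ maps onto $\bar N_0\otimes\Sym(P_e)$ with torsion kernel, where $\bar N_0$ is $N_0$ modulo its torsion. The target is good because $\bar N_0$ is a good $B$-module. So the kernel is finitely generated, hence good. Therefore $N'$ and $N$ are good.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:free}]
Let $M$ be generated by a finite functor $W$ of degree at most $g$. We use induction on $g$, starting from the zero module. Passing to an initial submodule as in Remark~\ref{re:basic}, we may assume that $M$ is also graded by the degree $\nu$ in $P_e$.

Take $h\in\cO(V_n)$ from Lemma~\ref{lem:free}, and write it as a polynomial $h(x)$ in the coordinates $P_e(V_n)$ with coefficients in $\bar B(V_n)$. Choose an even linear form $x_0:P_e(V_n)\to K$ such that $h(x_0)$ is not nilpotent. Let $H$ be a copy of $V_n$. Define a homomorphism $\cO(V\oplus H)\to\cO(V)$ as follows. On $\bar B$ it is induced by the projection to $V$. On $P_e(V\oplus H)$ it is the identity on $P_e(V)$, it is $x_0$ on $P_e(H)$, and it is zero on the mixed terms. Set
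\[ N(V)=M(V\oplus H)\otimes_{\cO(V\oplus H)}\cO(V). \]
Write $\deg$ for the total degree in $V\oplus H$. The two gradings $\mathrm{weight}-\deg$ and $\deg-e\nu$ vanish on $P_e$, so they descend to $N$. Adding the degree in $V$ to the first gives a weight grading on $N$. Subtracting the second from the degree in $V$ gives a grading as in Lemma~\ref{lem:semi}.

Choose an isomorphism $\bV\to\bV\oplus H$ that sends each $u\in V_n$ to $(u,u)$. It carries $h$ to an element with image $h(x+x_0)$ in $\cO(\bV)$. So $N(\bV)$ becomes free after inverting $h(x+x_0)$. This element acts on $\Tor_1^{\Sym(P_e)}(N,K)$ as $h(x_0)$, so $N$ is good by Lemma~\ref{lem:semi}.

The natural map $M\to N$ has torsion kernel. To see this, replace $x_0$ by $\tau^ex_0$ for a variable $\tau$. The resulting module $N_\tau$ over $\cO(\bV)[\tau]$ is graded by the degree in $H$, with $M(\bV)$ in degree zero, and $N(\bV)=N_\tau/(\tau-1)N_\tau$. A homogeneous element of $(\tau-1)N_\tau$ is killed by a power of $\tau$. But $N_\tau[1/h]$ is free, so such an element is killed by a power of $h$.

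The cokernel of $M\to N$ is generated by $W(V\oplus H)/W(V)$, which has degree less than $g$ in $V$. So it is good by induction, and hence the image is good. The kernel is then finitely generated and torsion, and we conclude that $M$ is good.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

The theorem on modules requires a Noetherian induction, with some care because radicals are not yet known to be finitely generated. We use the following lemma in two situations. In the first, $S=A$ is fixed and we consider all finitely generated $A$-modules. In the second, $S=\Sym(P_e)$ is fixed and we consider the finitely generated modules over all algebras $A=B\otimes S$ as above.

\begin{lem}\label{lem:dev}
Suppose that the following holds for every homogeneous prime $\fp\subseteq S$: if all modules killed by an ideal of $S$ larger than $\fp$ are good, then so are all modules killed by $\fp$. Then all modules are good.
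\end{lem}

\begin{proof}
Otherwise, by Theorem~\ref{thm:Dr}, there is a module $M$ that is not good and whose annihilator $I\subseteq S$ has $\sqrt{I(\bV)}$ maximal. Let $\fp$ be the largest ideal of $S$ with $\fp(\bV)\subseteq\sqrt{I(\bV)}$. It is homogeneous and proper.

If $\fp$ is not prime, then there are finitely generated homogeneous ideals $J_1,J_2\not\subseteq\fp$ with $J_1J_2\subseteq\fp$. By Lemma~\ref{lem:null}, $J_1^kJ_2^k\subseteq I$ for some $k$. Then $J_1^kM$ and $M/J_1^kM$ are good by maximality, a contradiction.

So $\fp$ is prime. By maximality and the hypothesis, all modules killed by $\fp$ are good. This applies to $S/\fp$, so $\fp$ is finitely generated. Then $\fp^kM=0$ for some $k$, and the modules $\fp^iM/\fp^{i+1}M$ are finitely generated and good. This is again a contradiction.
\end{proof}

\begin{proof}[Proof of Main Theorem III]
We use induction on the highest degree $e$ in $P$, and then on the number of summands of that degree.

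If $e=0$, filter $M$ by the powers of the ideal generated by the odd variables, so that we may assume that these act as zero. The Koszul homology is then the tensor product of that for the finitely many even variables, which has bounded weights, with $\Wedge^\bullet$ of the odd variables. So $M$ is good.

Let $e\geq1$ and apply Lemma~\ref{lem:dev} with $S=\Sym(P_e)$. Let $M$ be killed by a prime $\fp\subseteq S$, and assume that all modules killed by larger ideals are good.

\smallskip
{\em Case 1: $\fp\neq0$.} Use $\Lambda$ and torsion for the domain $S/\fp$. By Lemma~\ref{lem:free}, finitely generated torsion modules are good. If $M$ modulo its torsion is good, then that torsion is finitely generated and $M$ is good. So we may assume that $M(\bV)\subseteq M_\Lambda$.

Lemma~\ref{lem:relation}, applied to $S/\fp$, gives a decomposable $y=\sum_ia_ix_i$. Let $R_0=K[T_2,\ldots,T_t]$ act on $\Lambda$ by $T_i\mapsto a_i$. Since the $a_i$ are invariant, adjoining them to $S/\fp$ gives a domain $\cO$ with the same $\Lambda$. Likewise, the subspace $R_0M(\bV)$ of $M_\Lambda$ defines a finitely generated $R_0\otimes A$-module $M'$. Since $a_1=1$, an $R_0$-linear change of generators makes $y$ an element of $Q_1$. This change does not affect Koszul homology, so $M'$ is good by Proposition~\ref{prop:descent}.

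Filter $M'$ by the submodules $M^{(k)}$ obtained from $M$ by polynomials of degree at most $k$ in the $T_i$. Then $\bigoplus_{k\geq1}M^{(k)}/M^{(k-1)}$ is a finitely generated torsion $R_0\otimes A$-module, hence good. So the Koszul homology of $M'/M$ is linearly bounded, and therefore so is that of $M$.

\smallskip
{\em Case 2: $\fp=0$.} Fix $A$ and apply Lemma~\ref{lem:dev} to $A$ itself. Let $\fp'$ be a homogeneous prime of $A$, and set $\fb=\fp'\cap B$. If $\fp'\cap S\neq0$, then the modules killed by $\fp'$ are good by assumption. If $\fp'=\fb A$, then Proposition~\ref{prop:free} applies.

No other case occurs. Indeed, if $\fp'\neq\fb A$, evaluate the decomposable element of Lemma~\ref{lem:relation} on vectors of $V_m$, in the residue field $\Omega$ of $A/\fp'$. This places the even coordinates of $Q_1(V_m)$ in a field generated by the even coordinates of the other $Q_i(V_m)$ and $O(m^{e-1})$ further elements. But the number of even coordinates of $Q_1(V_m)$ grows like $m^e$. So for large $m$ some non-zero polynomial in the even coordinates of $P_e(V_m)$ vanishes in $\Omega$. By Lemma~\ref{lem:simple} a power of it lies in $\fp'$, and so $\fp'\cap S\neq0$.
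\end{proof}

\begin{re}\label{re:four}
Proposition~\ref{prop:forms} fails for $e=4$. The product of two generic bilinear forms is decomposable, but it vanishes on no subspace of finite codimension.
\end{re}

We now return to Lie algebras and to ordinary vector spaces. Let $L$ be the free Lie algebra on $V=K^\infty$, and set
\[ I=\gamma_{d+1}L,\qquad\fh=L/I,\qquad U=U(\fh),\qquad M=I/[I,I]. \]
The Fox derivation $D:L\to U\otimes V$ is defined by $Dx=1\otimes x$ for $x\in V$ and $D[u,v]=uDv-vDu$. It induces an embedding $M\subseteq U\otimes V$, the Magnus embedding for Lie algebras \cite{Shmelkin}. Composing $D$ with the multiplication $U\otimes V\to U$ gives the natural map $L\to U$. So, with $x$ running over a basis of $V$,
\begin{equation}\label{eq:fox}
\sum_xa_xx=0\quad\text{for all }\sum_xa_x\otimes x\in M.
\end{equation}

Give a homogeneous element of $\fh$ of degree $j$ the {\em cost} $\epsilon_j=3^{j-1}-1$, and let the cost of a product be the sum of the costs of its factors. Filter $U$ by the spans of the products of cost at least $n$. This filtration is finite in each degree. We have
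\[ \epsilon_{j+1}>2\epsilon_j\quad\text{and}\quad\epsilon_{i+j}>\epsilon_i+\epsilon_j, \]
so by the Poincar\'e--Birkhoff--Witt theorem the associated graded algebra is $\Sym(\fh)$. Call a non-empty product $b_1\cdots b_n$ of homogeneous elements of $\fh$ {\em admissible} if the number of factors of each degree is divisible by $d$.

\begin{lem}\label{lem:der}
For every admissible product $b_1\cdots b_n$ there is a derivation $\theta$ of $L$, with image in $I$, that acts on $M\subseteq U\otimes V$ as multiplication by $b_1\cdots b_n$ up to terms of higher cost.
\end{lem}

\begin{proof}
Order the factors by weakly decreasing degree, lift them to $L$, and let $j=\deg b_n$. For a basis vector $x$, put $z_{n+1}=x$ and $z_i=[b_i,z_{i+1}]$, and define $\theta x=z_1$. Since $n\geq d$, this lies in $I$. Hence $\theta$ acts trivially on $U$, and it sends $\sum_xa_x\otimes x\in M$ to $\sum_xa_xD(\theta x)$. Expanding,
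\[ D(\theta x)=b_1\cdots b_n\otimes x-\sum_{i=1}^nb_1\cdots b_{i-1}z_{i+1}Db_i. \]
The first term gives the required multiplication. We show that the others contribute only in higher cost.

Let $t=n-i\geq1$. If $t\geq d$, then $z_{i+1}$ vanishes in $U$. Otherwise $b_i,\ldots,b_n$ all have degree $j$, and $z_{i+1}$ is zero or has cost $\epsilon_{tj+1}>2^t\epsilon_j\geq(t+1)\epsilon_j$. This exceeds the cost of $b_i\cdots b_n$.

For $i=n$, equation \eqref{eq:fox} gives
\[ \sum_xa_xb_1\cdots b_{n-1}x\,Db_n=\sum_xa_x[b_1\cdots b_{n-1},x]\,Db_n. \]
The commutator replaces a factor of some degree $j'\geq j$ by one of degree $j'+1$. This raises the cost by more than $\epsilon_{j'}\geq\epsilon_j$, which outweighs the missing factor $b_n$.
\end{proof}

\begin{proof}[Proof of Main Theorem II]
Subvarieties of $\fN_c\fN_d$ correspond to the ideals $J\supseteq\gamma_{c+1}I$ of $L$ that are stable under all endomorphisms. We must prove the ascending chain condition for these. Each such $J$ is stable under $\GL$. It is spanned by values of multilinear polynomials, so it is also stable under all derivations of $L$.

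The representation $\fh$ is finite, so it suffices to treat the images of $J\cap\gamma_kI$ in $\gamma_kI/\gamma_{k+1}I$ for $1\leq k\leq c$. The iterated bracket maps $M^{\otimes k}$ onto this quotient. Let $J_k\subseteq M^{\otimes k}$ be the preimage. It is stable under $\GL$ and under the derivations of Lemma~\ref{lem:der}, acting by the Leibniz rule. Passing to the associated graded for the cost filtration preserves strict inclusions, and it turns $J_k$ into a $\GL$-stable subspace
\[ \bar J_k\subseteq S\otimes V^{\otimes k},\qquad S=\Sym(\fh)^{\otimes k}=\Sym(\fh^{\oplus k}). \]
By Lemma~\ref{lem:der}, this subspace is stable under multiplication by
\[ p(b)=b\otimes1\otimes\cdots\otimes1+\cdots+1\otimes\cdots\otimes1\otimes b \]
for every admissible $b$.

Let $\mu_d$ be the group of $d$-th roots of unity, and let $\mu_d^d$ scale the $d$ homogeneous components of $\fh$. Its invariants in $\Sym(\fh)$ are spanned by $1$ and the admissible products. In characteristic zero, the symmetric tensors in a tensor power of a commutative algebra are generated by the elements of the form $p(b)$. So $\bar J_k$ is a module over $S^G$, where $G$ is the finite group $\mu_d^d\wr S_k$.

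Finally, the $S^G$-module $S\otimes V^{\otimes k}$ is isomorphic to the $G$-invariant part of $S\otimes K[G]\otimes V^{\otimes k}$. An $S^G$-submodule of that part is recovered from the $S$-submodule that it generates by averaging over $G$. The $\GL$-stable $S$-submodules satisfy the ascending chain condition by hypothesis, so the $\bar J_k$ do as well.
\end{proof}

\begin{proof}[Proof of Main Theorem I]
Let $P$ be concentrated in degrees $1,2,3$, and use the degree as the weight. Every $\GL$-stable submodule $N$ of $\Sym(P)\otimes W$ is then graded. The quotient by $N$ is good by Main Theorem III, so $N$ is finitely generated by Remark~\ref{re:basic}. This is the hypothesis of Main Theorem II for $d=3$.
\end{proof}

\end{document}
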